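\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\tp{\operatorname{tp}}

\begin{document}
\title[Iterated sums and products in prime fields]{The Erd\H{o}s--Szemer\'edi exponent for iterated sums and products in prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Write $kA$ and $A^{(k)}$ for the $k$-fold sumset and product set of $A\subset\F_p$. We prove that for every $\eps>0$ there is $k$ such that
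$$
\max(|kA|,|A^{(k)}|)\geq |A|^{2-\eps}
$$
for every prime $p$ and every $A$ with $|A|\leq p^{1/k}$. Incidence geometry gives the exponent $3/2$, and for $k=2$ the exponent $2$ is known to fail. We deduce the inequality from an essentially optimal bound for the additive energy between a set with few sums and a set with few products. The main tool is a version of Flanders' argument on matrices of bounded rank, for approximate subgroups of a field.
\end{abstract}

\maketitle

\section{Introduction}

For a subset $A$ of the prime field $\F_p$ and a positive integer $k$, put
$$
kA=\{a_1+\cdots+a_k: a_i\in A\},\qquad A^{(k)}=\{a_1\cdots a_k: a_i\in A\}.
$$
Erd\H{o}s and Szemer\'edi \cite{ES} conjectured, for sets of integers, that one of $2A$ and $A^{(2)}$ has size $|A|^{2-o(1)}$. We study the extent to which this exponent survives in $\F_p$.

Bourgain, Katz and Tao \cite{BKT} obtained the first exponent larger than $1$. Mohammadi and Stevens \cite{MS} reached $5/4$. The Szemer\'edi--Trotter theorem in positive characteristic, proved by Lewko \cite{Lewko} and by Miao and Xie \cite{MX}, has led to further progress, including the exponent $49/38-\eps$ for $|A|\leq p^{1/3}$ in \cite{Lewko}. Large sets are much better understood. Garaev \cite{Garaev} found the correct order of magnitude for $|A|>p^{2/3}$, and Shao \cite{Shao} found the exact constant for sets of positive density. In the other direction, Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} disproved the conjecture over $\R$, and hence also for small subsets of $\F_p$.

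One may still hope to recover the exponent $2$ by using more summands and factors. Over $\Z$, Bourgain and Chang \cite{BC} showed that $\max(|kA|,|A^{(k)}|)\geq|A|^b$ once $k$ is large in terms of $b$. The same is now known over $\R$; see \cite[Section 1.1]{BSSZ}. The proofs use prime factorization or the subspace theorem, and neither is available in $\F_p$. Results can be transferred from characteristic zero when $A$ is extremely small in terms of $p$ \cite{Grosu}, and Kerr, Mello and Shparlinski \cite{KMS} used such a transfer for small sets of bounded additive doubling. For arbitrary sets whose size is a power of $p$, the best exponent we know from earlier work is $3/2-\eps$. It comes from applying Elekes' incidence argument \cite{Elekes} to suitable iterated sum and product sets. Our first result raises it to $2-\eps$.

\begin{theorem}\label{thm:ES}
For every $\eps>0$ and $b\geq2$ there is a positive integer $k$ with the following property. If $p$ is prime and $A\subset\F_p$ satisfies $|A|\leq p^{1/k}$, then
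$$
|kA|\geq|A|^b\qquad\text{or}\qquad |A^{(k)}|\geq|A|^{2-\eps}.
$$
\end{theorem}

The argument of \cite{Shao} places $A$ inside one additively structured set and one multiplicatively structured set, and then uses character sums to show that these two sets are independent. Character sums give nothing when both sets have fewer than $p^{1/2}$ elements. Our main result is an independence statement for small sets.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $c>0$ such that the following holds for all sufficiently large $N$ and all primes $p\geq N^{1/c}$. Let $S\subset\F_p$ and $T\subset\F_p^\times$ have at most $N$ elements each, and suppose that
$$
|S+S|\leq N^c|S|,\qquad |T\cdot T|\leq N^c|T|.
$$
Then
\begin{equation}\label{eq:main}
|\{(t,t')\in T^2: t'-t\in S-S\}|\leq N^\eps|T|.
\end{equation}
\end{theorem}

In particular, the equation $s+t=s'+t'$ has at most $N^\eps|S||T|$ solutions with $s,s'\in S$ and $t,t'\in T$. For $|S|=|T|=N$ this is $N^{2+\eps}$, whereas Rudnev's point-plane theorem \cite{Rudnev} gives $N^{5/2+O(c)}$. It also follows that every translate of $S$ contains at most $N^{\eps/2}|T|^{1/2}$ elements of $T$. The theorem applies, for instance, to a coset of a multiplicative subgroup and a proper generalized arithmetic progression of rank up to $c\log_2N$.

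\begin{example}
The pairs with $t=t'$ show that \eqref{eq:main} is optimal up to the factor $N^\eps$. A restriction to a power of $p$ is also needed, by a construction of Garaev \cite{Garaev}. A geometric progression with $H$ distinct terms meets some interval of length $H$ in a set $A$ with $|A|\geq H^2/p$, and then
$$
\max(|kA|,|A^{(k)}|)\leq kH\leq k(p|A|)^{1/2}.
$$
So no fixed $k$ gives the exponent $2$ beyond $|A|=p^{1/3}$.
\end{example}

We do not obtain the full analogue of the Bourgain--Chang theorem, which we expect to be true.

\begin{conjecture}\label{conj}
For every $b$ there is $k$ such that $\max(|kA|,|A^{(k)}|)\geq|A|^b$ whenever $A\subset\F_p$ and $|A|\leq p^{1/k}$.
\end{conjecture}

\begin{remark}
The proofs work unchanged in every field of characteristic $p$, with the size conditions stated in terms of $p$. They use compactness, so they give no explicit values of $k$ or $c$.
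\end{remark}

Our method does give arbitrarily large exponents for a close variant of Conjecture \ref{conj}, in which each summand is a product of two elements.

\begin{theorem}\label{thm:BC}
For every $b\geq 1$ there is $k$ such that, for every prime $p$ and every $A\subset\F_p$ with $|A|\leq p^{1/k}$,
$$
\max(|k(A\cdot A)|,|A^{(k)}|)\geq|A|^b.
$$
\end{theorem}

\section{Proof outline of Theorem \ref{thm:ES}}\label{sec:outline}

We first reduce Theorem \ref{thm:ES} to Theorem \ref{thm:main}, using the usual pigeonhole argument for iterated sumsets.

\begin{proof}[Proof of Theorem \ref{thm:ES} assuming Theorem \ref{thm:main}]
Let $k=2^r$ be large, and suppose that both inequalities fail. Then $|A|\geq2$ and $p\geq 2^k$, so
$$
N:=|A|^b>|kA|\geq k+1.
$$
Thus $N$ and $|A|$ are large, and $p\geq N^{k/b}$. Put $A_*=A\setminus\{0\}$. There are $i,j<r$ such that the sumset $S=2^iA$ has additive doubling at most $N^{1/r}$ and $A_*^{(2^j)}$ has multiplicative doubling at most $N^{1/r}$. Some dilate $T$ of the latter set contains $A_*$, and $A-A\subset S-S$. Theorem \ref{thm:main}, applied with $\eps/(2b)$, gives
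$$
(|A|-1)^2\leq|A|^{\eps/2}|T|\leq|A|^{2-\eps/2}.
$$
This is false for large $|A|$.
\end{proof}

The proof of Theorem \ref{thm:main} takes place in a limit of supposed counterexamples, where sets of small doubling become groups. We describe this setting and then state the two propositions that we need.

\subsection{Thin groups and their multipliers}

Fix a nonprincipal ultrafilter on the positive integers, real numbers $N_\nu\to\infty$, and primes $p_\nu$ with
\begin{equation}\label{eq:char}
\log p_\nu/\log N_\nu\to\infty.
\end{equation}
The ultraproduct $K$ of the fields $\F_{p_\nu}$ has characteristic zero. A subset $X\subset K^r$ is \emph{internal} if it is an ultraproduct of sets $X_\nu\subset\F_{p_\nu}^r$. Its \emph{dimension} is the ultralimit
$$
\delta(X)=\lim_\nu\frac{\log|X_\nu|}{\log N_\nu}.
$$
This is Hrushovski's coarse pseudofinite dimension \cite{Hrushovski}.

We use a countable language containing the ring operations and symbols for countably many prescribed internal sets. We enlarge it so that, for each formula $\varphi(x,y)$ and each rational $\alpha$, the condition $|\{x:\varphi(x,y)\}|\geq N_\nu^\alpha$ on $y$ is also given by a formula. Parameter sets $C\subset K$ are always countable. A set is \emph{type-definable} over $C$ if it is the intersection of a decreasing sequence of $C$-definable sets $X_i$. Its dimension is $\inf_i\delta(X_i)$, which does not depend on the choice of $C$ or of the $X_i$.

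\begin{definition}
A \emph{thin group} is a type-definable additive subgroup of some $K^r$ that has finite dimension. For thin groups $V,W\subset K^r$, put
$$
[V:W]=\delta(V)-\delta(V\cap W).
$$
\end{definition}

\begin{definition}
For thin groups $V,W\subset K$, the set of \emph{multipliers} from $V$ to $W$ is
$$
M(V,W)=\{x\in K:[xV:W]=0\},
$$
where $xV$ is the dilate of $V$ by $x$.
\end{definition}

For example, the residues of the integers of size at most $N^{a+o(1)}$ form a thin group $V_a$ of dimension $a$, and $V_b\subset M(V_a,V_{a+b})$. It is helpful to think of thin groups as finite-dimensional vector spaces over $\Q$.

\subsection{Multiplicative growth of multipliers}

The first ingredient says that a large set of multipliers cannot be contained in a multiplicative approximate group.

\begin{proposition}[Growth of multipliers]\label{prop:growth}
Let $V,W\subset K$ be thin groups with $\delta(V)>0$. Let $\Lambda\subset M(V,W)\setminus\{0\}$ be type-definable with $\delta(\Lambda)>0$. Then $\delta(\Lambda^{(k)})\to\infty$ as $k\to\infty$.
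\end{proposition}

We prove this by comparing two estimates for the dimension spanned by monomials of degree $s$. After shrinking $\Lambda$, this dimension is $O(s^D)$ for some $D$. On the other hand, boundedly many generic elements of any large subset of $\Lambda$ already span dimension $\gg s^{1/2}$. If $\delta(\Lambda^{(k)})$ were bounded, then on a large subset the monomials of degree $s$ could be rewritten as monomials of degree $O(s^{1/(2D+1)})$. The two estimates would then conflict.

\subsection{Finding multipliers}

The second ingredient produces multipliers from any failure of \eqref{eq:main}.

\begin{proposition}[Existence of multipliers]\label{prop:exist}
Let $S\subset K$ be a thin group containing $1$. Let $T\subset K^\times$ be definable, with $\delta(T^{(n)}/T^{(n)})\leq\tau<\infty$ for all $n$. Suppose that
$$
\delta(\{(y,y')\in T^2:y'-y\in S\})>\tau.
$$
Then there are thin groups $V,W\subset K$ with $\delta(V)>0$ and $\delta(T\cap M(V,W))>0$.
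\end{proposition}

Here the idea is to concatenate dilates of the pairs $(y,y')$ into a walk. Counting walks shows that certain dilates of $S$ are additively dependent, and we extract multipliers from this dependence. Theorem \ref{thm:main} follows because the conclusion of Proposition \ref{prop:exist} contradicts Proposition \ref{prop:growth}.

Section \ref{sec:dim} collects the basic properties of dimension. Section \ref{sec:derivative} proves a differentiation lemma on which both propositions rest. We prove Proposition \ref{prop:growth} in Section \ref{sec:growth} and Proposition \ref{prop:exist} in Section \ref{sec:exist}, and deduce the theorems in Section \ref{sec:deduction}.

\section{Dimension and thin groups}\label{sec:dim}

By compactness of the ultraproduct, a decreasing sequence of nonempty type-definable sets has nonempty intersection, and the image of a type-definable set under a definable map is type-definable. For a tuple $a$, let $\tp(a/C)$ be the intersection of all $C$-definable sets containing $a$, and let $\delta(a/C)$ be its dimension. We use the following standard facts; see \cite[Section 2.1]{BB}, where the arguments do not depend on the fields involved.

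\begin{itemize}
\item[(D1)] If $X\neq\emptyset$ is type-definable over $C$, then $\delta(a/C)\leq\delta(X)$ for all $a\in X$, and equality holds for some $a\in X$. Such an $a$ is called \emph{generic} in $X$ over $C$.
\item[(D2)] For all tuples $a,b$ we have $\delta(a,b/C)=\delta(a/C)+\delta(b/C,a)$.
\item[(D3)] If $X\subset K^r\times K^{r'}$ is type-definable over $C$, with fibres $X_b\subset K^r$, then $\{b:\delta(X_b)\geq\alpha\}$ is type-definable over $C$ for each real $\alpha$. In particular, $\delta(X_b)$ depends only on $\tp(b/C)$.
\end{itemize}

Unless it is specified otherwise, $C$ denotes a parameter set over which the objects given in the statement being proved are type-definable.

If $V$ is thin and $\phi$ is a $K$-linear map, then $\phi V$ and $V\cap\ker\phi$ are thin, and
\begin{equation}\label{eq:rank}
\delta(V)=\delta(\phi V)+\delta(V\cap\ker\phi).
\end{equation}
Indeed, the fibres of $\phi$ on $V$ are cosets of $V\cap\ker\phi$. Applying (D2) to $(\phi v,v)$ with $v$ generic in $V$ gives one inequality. Choosing $\phi v$ generic in $\phi V$, and then $v$ generic in its fibre, gives the other.

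Applied to the addition map on $V\times W$, formula \eqref{eq:rank} shows that $[V:W]=\delta(V+W)-\delta(W)$. Hence $[V:W]$ is increasing in $V$ and decreasing in $W$. Moreover $[U+V:W]=[U:V+W]+[V:W]$, so
$$
[U+V:W]\leq[U:W]+[V:W],\qquad [U:W]\leq[U:V]+[V:W].
$$
It follows that $M(V,W)$ is an additive group, and that
\begin{equation}\label{eq:compose}
M(V,W)\cdot M(U,V)\subset M(U,W),\qquad M(V,W)\subset M\Big(\sum_ic_iV,\sum_ic_iW\Big)
\end{equation}
for any finitely many $c_i\in K$. Since
$$
[xV:W]=\delta(V)-\delta(\{v\in V:xv\in W\}),
$$
the group $M(V,W)$ is type-definable over the parameters of $V$ and $W$, by (D3). If $\delta(V)>0$, then each multiplier is a ratio $w/v$ with $w\in W$ and $0\neq v\in V$, so $M(V,W)$ is thin.

\begin{lemma}\label{lem:symmetry}
Let $U,V,W\subset K$ be thin, with $U\subset M(V,W)$. Then $\delta(V\cap M(U,W))=\delta(V)$.
\end{lemma}

\begin{proof}
Take $u$ generic in $U$ over $C$, and $v$ generic in $\{v\in V:uv\in W\}$ over $C,u$. Then $\delta(u,v/C)=\delta(U)+\delta(V)$. This forces $\delta(v/C)=\delta(V)$ and $\delta(u/C,v)=\delta(U)$. The second equality shows that $v\in M(U,W)$, and the first then gives the result.
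\end{proof}

The next lemma is the only place where we use the full strength of \eqref{eq:char}. It relies on the incidence theorem \cite[Theorem 1]{Lewko}: over a field of characteristic $p$, any $m$ points and $n$ lines in the plane have at most
\begin{equation}\label{eq:ST}
3(mn)^{2/3}+m+n+2mn/p
\end{equation}
incidences.

\begin{lemma}\label{lem:CD}
Let $V,W\subset K$ be thin and put $E=M(V,W)$. If $\delta(V)>0$ and $\delta(E)>0$, then $\delta(W)\geq\delta(V)+\delta(E)$.
\end{lemma}

\begin{proof}
Consider the points $V\times W$ and the lines with slope in $E$ and intercept in $W$. Each triple $(x,v,w)\in E\times V\times W$ with $xv\in W$ gives an incidence at the point $(v,xv+w)$. By (D1) and (D2), these triples form a set of dimension $\delta(E)+\delta(V)+\delta(W)$. Apply \eqref{eq:ST} to internal supersets of $E,V,W$ whose dimensions approach those of $E,V,W$. The last term is negligible by \eqref{eq:char}, so
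$$
\delta(E)+\delta(V)+\delta(W)\leq\max\Big(\tfrac23\big(\delta(E)+\delta(V)+2\delta(W)\big),\ \delta(V)+\delta(W),\ \delta(E)+\delta(W)\Big).
$$
The second and third entries are smaller than the left side. The first entry gives the claim.
\end{proof}

\section{A differentiation lemma}\label{sec:derivative}

If a matrix has maximal rank in a linear space of matrices over an infinite field, then every member of the space maps its kernel into its image. This observation goes back to Flanders \cite{Flanders}, and a form of it underlies the comparison of analytic rank and slice rank in \cite{AKZ,CM}. We need an analogue for thin groups. Since no algebraic geometry is available for them, we argue by interpolation at integers.

\begin{lemma}\label{lem:derivative}
Let $V\subset K^r$ and $E\subset K^m$ be thin. Let $\phi_a:K^r\to K^{r'}$ be a matrix whose entries are polynomials in $a\in K^m$. Then there is $a\in E$ such that, for every $x\in E$,
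$$
[(\partial_x\phi_a)(V\cap\ker\phi_a):\phi_aV]=0.
$$
Here $\partial_x\phi_a$ is the coefficient of $t$ in $\phi_{a+tx}$.
\end{lemma}

\begin{proof}
Let $\rho=\sup_{a\in E}\delta(\phi_aV)\leq\delta(V)$. By (D3), the nonempty sets $\{a\in E:\delta(\phi_aV)\geq\rho-1/i\}$ are type-definable. Hence some $a\in E$ attains $\rho$. Fix $x\in E$ and write
$$
\phi_{a+tx}=\psi(t)=\psi_0+\psi_1t+\cdots+\psi_et^e,\qquad Z=V\cap\ker\psi_0.
$$
Let $P$ be the thin group of all polynomials $\psi(t)f(t)$, where $f$ has degree less than $n$ and coefficients in $V$. We estimate $\delta(P)$ in two ways.

Since $K$ has characteristic zero, an element of $P$ is determined by its values at $t=1,\dots,n+e$. At each such $t$ we have $f(t)\in V$ and $a+tx\in E$. Therefore
$$
\delta(P)\leq(n+e)\rho.
$$

Next let $P_j$ consist of the elements of $P$ that are divisible by $t^j$. Taking the coefficient of $t^j$ is a linear map on $P_j$ with kernel $P_{j+1}$. For $1\leq j<n$ its image contains $\psi_0V+\psi_1Z$, as we see from $f=t^jv+t^{j-1}z$ with $v\in V$ and $z\in Z$. By \eqref{eq:rank},
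$$
\delta(P)\geq(n-1)\,\delta(\psi_0V+\psi_1Z).
$$
Letting $n\to\infty$ gives $\delta(\psi_0V+\psi_1Z)\leq\rho=\delta(\psi_0V)$, as required.
\end{proof}

As a first application, we replace the target of a group of multipliers by a finite sum of dilates of the source.

\begin{lemma}\label{lem:generate}
Let $V,W,E\subset K$ be thin with $E\subset M(V,W)$, and let $m\geq1$. There are $a=(a_1,\dots,a_m)\in E^m$ and a thin group $V'\subset V$ such that
$$
\delta(V')\geq\delta(V)-\frac{\delta(W)}m,\qquad E\subset M(V',a_1V+\cdots+a_mV).
$$
Moreover, $V'$ is type-definable over $a$ and the parameters of $V$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:derivative} to $V^m$, $E^m$ and $\phi_a(v_1,\dots,v_m)=\sum_i a_iv_i$. We have $[\phi_aV^m:W]=0$, so the kernel of $\phi_a$ on $V^m$ has dimension at least $m\delta(V)-\delta(W)$. One of its coordinate projections, say the $i$th, therefore has dimension at least $\delta(V)-\delta(W)/m$. Call this projection $V'$. For $x\in E$, differentiating in the direction with $x$ in position $i$ and zeros elsewhere gives $[xV':\phi_aV^m]=0$.
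\end{proof}

The last sentence of the lemma will be important. The group $E$ may depend on many parameters, but the larger group of multipliers that contains it depends only on $V$ and $a$.

\section{Multiplicative growth of multipliers}\label{sec:growth}

We now prove the two estimates described in Section \ref{sec:outline}, starting with the one that gives polynomial growth.

\begin{lemma}\label{lem:upper}
Let $V,W,\Lambda$ be as in Proposition \ref{prop:growth}. There are a type-definable set $\Lambda'\subset\Lambda$ and a thin group $U\subset K$, both of positive dimension, and elements $c_1,\dots,c_D\in K$, such that
$$
\Lambda'\subset M(U,c_1U+\cdots+c_DU).
$$
\end{lemma}

\begin{proof}
Put $U=M(V,W)\supset\Lambda$ and $V_0=V\cap M(U,W)$. Then $U\subset M(V_0,W)$ and $V_0\subset M(U,W)$. By Lemma \ref{lem:symmetry}, $\delta(V_0)=\delta(V)$. Choose $m$ with $\delta(W)/m<\min(\delta(V),\delta(\Lambda))$.

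By Lemma \ref{lem:generate}, there are $a_1,\dots,a_m$ and a thin group $V'\subset V_0$ of positive dimension with $U\subset M(V',\sum_ia_iV_0)$. Lemma \ref{lem:symmetry} then provides a nonzero element
$$
v\in M\Big(U,\sum_ia_iV_0\Big).
$$
Now apply the same two lemmas with the roles of $U$ and $V_0$ exchanged. We obtain $b_1,\dots,b_m$ and a thin group $U'\subset U$ with
$$
\delta(U')>\delta(U)-\delta(\Lambda),\qquad U'\subset M\Big(V_0,\sum_jb_jU\Big).
$$
By \eqref{eq:compose},
$$
U'\subset M\Big(U,\sum_{i,j}\frac{a_ib_j}vU\Big).
$$

Finally, take $(\lambda,u)$ generic in $\Lambda\times U'$ over a set $C$ containing all parameters used so far, and put $c=\lambda+u\in U$. By (D2),
$$
\delta(\lambda/C,c)\geq\delta(\Lambda)+\delta(U')-\delta(U)>0.
$$
Thus $\Lambda'=\Lambda\cap(c+U')$ has positive dimension. It satisfies the conclusion with the elements $c$ and $a_ib_j/v$.
\end{proof}

For the lower bound, write $\gamma^\alpha=\gamma_1^{\alpha_1}\cdots\gamma_n^{\alpha_n}$ and $|\alpha|=\sum_i\alpha_i$, where $\alpha\in\Z_{\geq0}^n$.

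\begin{lemma}\label{lem:lower}
Let $R,V\subset K$ be thin, and let $\Gamma\subset R$ be type-definable with $\delta(\Gamma)\geq\eps>0$. Let $n\geq2\delta(R)/\eps$. There is $\gamma\in\Gamma^n$ such that, for every $s\geq1$, the dimension $d$ of $\sum_{|\alpha|\leq s}\gamma^\alpha V$ satisfies
$$
(s+1)\delta(V)\leq d\,(1+2d/\eps).
$$
\end{lemma}

\begin{proof}
Take $\gamma$ generic in $\Gamma^n$ over $C$, and put
$$
B_j=\sum_{|\alpha|\leq j}\gamma^\alpha V,\qquad E=R\cap\bigcap_{0\leq j<s}M(B_j,B_{j+1}).
$$
The thin group $E$ contains every $\gamma_i$.

Let $P$ be the thin group of polynomials of degree at most $s$ with coefficients in $V$. Consider the maps
$$
J_{j,z}f=(f(z),f'(z),\dots,f^{(j)}(z)).
$$
Choose $z\in E$ by applying Lemma \ref{lem:derivative} to the direct sum $J_{0,z}\oplus\cdots\oplus J_{s-1,z}$ on $P^s$. For $0\leq j\leq s$ put
$$
Q_j=\{f^{(j)}(z):f\in P,\ f(z)=\cdots=f^{(j-1)}(z)=0\}.
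$$
The map $J_{s,z}$ is injective on $P$, so \eqref{eq:rank} gives
\begin{equation}\label{eq:jets}
\sum_{j=0}^s\delta(Q_j)=\delta(P)=(s+1)\delta(V).
\end{equation}
By \eqref{eq:compose} we have $z^j\in M(V,B_s)$ for $0\leq j\leq s$. Since $Q_0=\sum_{j\leq s}z^jV$, it follows that $\delta(Q_0)\leq d$.

For $x\in E$, the derivative $\partial_xJ_{j,z}$ maps $P\cap\ker J_{j,z}$ onto $\{0\}^j\times xQ_{j+1}$. The intersection of $J_{j,z}P$ with $\{0\}^j\times K$ is $\{0\}^j\times Q_j$. The index in Lemma \ref{lem:derivative} is the sum of the indices for the direct summands, so each of these vanishes. In other words,
$$
E\subset E':=\bigcap_{0\leq j<s}M(Q_{j+1},Q_j).
$$
The group $E'$ is type-definable over $C,z$, and it contains each $\gamma_i$. Since $z\in R$,
$$
n\,\delta(E')\geq\delta(\gamma/C,z)\geq n\eps-\delta(R)\geq n\eps/2.
$$

Lemma \ref{lem:CD} now shows that $\delta(Q_j)\geq\delta(Q_{j+1})+\eps/2$ whenever $\delta(Q_{j+1})>0$. Hence every term in \eqref{eq:jets} is at most $d$, and at most $1+2d/\eps$ terms are nonzero.
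\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
The sequence $\delta(\Lambda^{(k)})$ is nondecreasing. Suppose that it is bounded. Replace $\Lambda$ by the subset from Lemma \ref{lem:upper}, and take $U,c_1,\dots,c_D$ as in that lemma. Enlarge $C$ to contain the parameters of these objects. Put $U_r=\sum_{|\alpha|=r}c^\alpha U$. By \eqref{eq:compose},
\begin{equation}\label{eq:poly}
\Lambda^{(r)}\subset M(U,U_r),\qquad\delta(U_r)\leq(r+1)^D\delta(U).
\end{equation}
Set
$$
R=M(U,U_1),\qquad\eps=\delta(\Lambda)/2,\qquad L=2D+1,\qquad\tau=\lim_{k\to\infty}\delta(\Lambda^{(k)}).
$$
Fix integers $n\geq2\delta(R)/\eps$ and $k$ with $\delta(\Lambda^{(k)})\geq\tau-\eps/L$. Then let $q$ be a large integer.

Take $(\lambda_0,y_0,\dots,y_{L-1})$ generic in $\Lambda\times(\Lambda^{(k)})^L$ over $C$, and put $g_j=\lambda_0^{q^j}y_j$. Each $g_j$ lies in a product set of $\Lambda$, so $\delta(g_j/C)\leq\tau$. By (D2),
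$$
\delta(\lambda_0/C,g_0,\dots,g_{L-1})\geq2\eps+(L\tau-\eps)-L\tau=\eps.
$$
Therefore the type-definable set
$$
\Lambda_0=\{\lambda\in\Lambda:g_j\lambda^{-q^j}\in\Lambda^{(k)}\text{ for }0\leq j<L\}
$$
has dimension at least $\eps$. Put $\Gamma=\lambda_0^{-1}\Lambda_0$. It lies in the thin group $\lambda_0^{-1}R$, whose dimension is $\delta(R)$, and
\begin{equation}\label{eq:powers}
y_j\gamma^{-q^j}\in\Lambda^{(k)}\qquad(\gamma\in\Gamma,\ 0\leq j<L).
\end{equation}

Apply Lemma \ref{lem:lower} to $\Gamma$, with $U$ in place of $V$ and $s=q^L-1$. We obtain $\gamma_1,\dots,\gamma_n\in\Gamma$ for which $d=\delta(\sum_{|\alpha|\leq s}\gamma^\alpha U)$ satisfies
\begin{equation}\label{eq:lower}
q^L\delta(U)\leq d\,(1+2d/\eps).
\end{equation}

To bound $d$ from above, put
$$
\xi=\prod_{i=1}^n\gamma_i^{-s}\prod_{j=0}^{L-1}y_j^{nq}.
$$
Given $\alpha$ with $|\alpha|\leq s$, expand $s-\alpha_i=\sum_{j<L}\beta_{ij}q^j$ in base $q$. By \eqref{eq:powers},
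$$
\xi\gamma^\alpha=\prod_{i=1}^n\prod_{j=0}^{L-1}\big(y_j\gamma_i^{-q^j}\big)^{\beta_{ij}}y_j^{\,q-\beta_{ij}}\in\Lambda^{(knLq)}.
$$
The factor $\xi$ is nonzero and does not depend on $\alpha$. So \eqref{eq:poly} gives
$$
d\leq(knLq+1)^D\delta(U).
$$
The quantities $k,n,L,D,\eps$ and $\delta(U)>0$ do not depend on $q$. Since $L>2D$, this contradicts \eqref{eq:lower} for large $q$.
\end{proof}

\section{Finding multipliers}\label{sec:exist}

The counting argument for Proposition \ref{prop:exist} produces multipliers only up to a small error. The following lemma removes that error.

\begin{lemma}\label{lem:exact}
Let $U,V,W\subset K$ be thin, let $\Lambda\subset U$ be type-definable and nonempty, and let $\eta\geq0$. Suppose that $[yV:W]\leq\eta$ for all $y\in\Lambda$, and that
$$
\eta\,\delta(U)<\delta(V)\,\delta(\Lambda).
$$
Then there are thin groups $V',W'$ with $\delta(V')>0$ and $\delta(\Lambda\cap M(V',W'))>0$.
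\end{lemma}

\begin{proof}
Take $y=(y_1,\dots,y_n)$ generic in $\Lambda^n$ over $C$, and put
$$
W^*=W+y_1V+\cdots+y_nV,\qquad E=U\cap M(V,W^*).
$$
Then $\delta(W^*)\leq\delta(W)+n\eta$, and every $y_i$ lies in $E$. Apply Lemma \ref{lem:generate} to $V,W^*,E$ with $m=\lfloor\delta(W^*)/\delta(V)\rfloor+1$. It gives $a\in U^m$ and a thin group $V'$ of positive dimension such that every $y_i$ lies in $M(V',W')$, where $W'=\sum_ja_jV$. Both $V'$ and $W'$ are type-definable over $C,a$. Hence
$$
n\,\delta(\Lambda\cap M(V',W'))\geq\delta(y/C,a)\geq n\,\delta(\Lambda)-m\,\delta(U).
$$
Since $m\leq n\eta/\delta(V)+O(1)$, the right side is positive for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
Add the parameters of $S$ and $T$ to the language. Let $G$ be the multiplicative group generated by $T$. It is a union of definable sets of dimension at most $\tau$, so each element of $G$ has dimension at most $\tau$ over any parameter set. By hypothesis there is $(t,t')\in T^2$ with $t'-t\in S$ and $\delta(t,t')=\tau+\eps$ for some $\eps>0$.

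\emph{Step 1: dependent dilates of $S$.} Fix $n>\tau/\eps$ and take $((y_i,y_i'))_{i\leq n}$ generic in $\tp(t,t')^n$. Put $h_i=y_i'-y_i\in S$. Starting from $x_0=1$, define elements of $G$ by
$$
\lambda_i=x_{i-1}/y_i,\qquad x_i=\lambda_iy_i'=x_{i-1}+\lambda_ih_i.
$$
The tuples $\lambda=(\lambda_i)$ and $h=(h_i)$ together determine all the pairs $(y_i,y_i')$. Therefore
$$
\delta(h/\lambda,x_n)\geq n(\tau+\eps)-(n+1)\tau>0.
$$
Since $\sum_i\lambda_ih_i=x_n-1$, the map $(s_i)\mapsto\sum_i\lambda_is_i$ on $S^n$ has a fibre of positive dimension. By \eqref{eq:rank}, $\delta(\sum_i\lambda_iS)<n\delta(S)$. So for some $i\geq2$, the group $\lambda_iS$ meets $\sum_{j<i}\lambda_jS$ in positive dimension. Fix such an $i$ and put
$$
C=\{\lambda_1,\dots,\lambda_{i-1}\},\qquad X=S+\sum_{j<i}\lambda_jS,\qquad x=x_{i-1},\qquad y=y_i.
$$
The thin group $X$ is type-definable over $C$. It contains $x$, because $1\in S$, and
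$$
\sigma:=\delta(X\cap(x/y)S)>0.
$$

Both $C$ and $x$ are determined by the first $i-1$ pairs. By genericity,
$$
\delta(y/C,x)=\delta(y/C)=\delta(t).
$$
The set $C$ is already determined by the first $i-2$ pairs and $y_{i-1}$. Over these data, $x=\lambda_{i-1}y'_{i-1}$ has dimension $\delta(t'/t)$. Thus $\delta(x/C)\geq\delta(t'/t)$, and (D2) gives
\begin{equation}\label{eq:indep}
\delta(x/C,y)=\delta(x/C),\qquad\delta(x/C)+\delta(y/C)\geq\tau+\eps.
\end{equation}

\emph{Step 2: approximate multipliers.} Fix an integer $m>\delta(X)^2/(\sigma\eps)$. Take $(z_1,\dots,z_m)$ generic in $\tp(x/C,y)^m$ over $C,y$. Each $z_j$ lies in $X\cap G$. By (D3), each of the groups
$$
V_j=X\cap(z_j/y)S
$$
has dimension $\sigma$. They all lie in $X$, so for some $j\leq m$ we have
$$
[V_j:V_1+\cdots+V_{j-1}]\leq\eta:=\delta(X)/m.
$$
Put
$$
\mu=z_j/y,\qquad V=V_j=X\cap\mu S,\qquad W=\sum_{l<j}z_lS,\qquad U=\mu^{-1}X.
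$$
Since $yV_l\subset z_lS$, we have
\begin{equation}\label{eq:approx}
y\in T\cap U,\qquad[yV:W]\leq\eta.
\end{equation}

The groups $U,V,W$ are type-definable over $C'=C\cup\{z_1,\dots,z_{j-1},\mu\}$. Fixing these parameters leaves $y$ with positive dimension. Indeed, \eqref{eq:indep} gives
$$
\delta(y,z_1,\dots,z_j/C)=\delta(y/C)+j\,\delta(x/C),
$$
whereas $\mu\in G$ implies
$$
\delta(z_1,\dots,z_{j-1},\mu/C)\leq(j-1)\,\delta(x/C)+\tau.
$$
Subtracting, and using \eqref{eq:indep} again, we find $\delta(y/C')\geq\eps$.

By (D3), every element of $\Lambda=\tp(y/C')$ satisfies \eqref{eq:approx}. Finally,
$$
\eta\,\delta(U)=\delta(X)^2/m<\sigma\eps\leq\delta(V)\,\delta(\Lambda).
$$
Since $\Lambda\subset T$, Lemma \ref{lem:exact} completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:BC}}\label{sec:deduction}

It remains to pass from finite sets to thin groups. In the next lemma, integer multiples of a set denote iterated sumsets.

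\begin{lemma}\label{lem:hull}
Let $Y\subset K$ be internal, with $0\in Y=-Y$ and $\sup_n\delta(nY)<\infty$. After countably many internal sets are added to the language, $Y$ is contained in a thin group.
\end{lemma}

\begin{proof}
We may represent $Y$ by symmetric sets $Y_\nu$ containing $0$. Fix $b>\sup_n\delta(nY)$. For almost all $\nu$, in the sense of the ultrafilter, there is a largest integer $0\leq m_\nu\leq\nu$ with $|2^{m_\nu}Y_\nu|\leq N_\nu^b$. For each fixed $i\geq 0$ we have $m_\nu\geq i$ for almost all $\nu$. Let $Z_i$ be the ultraproduct of the sets $2^{m_\nu-i}Y_\nu$. Then $Y\subset Z_i$, $Z_{i+1}-Z_{i+1}\subset Z_i$ and $\delta(Z_i)\leq b$. So $\bigcap_iZ_i$ is the required group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the theorem fails for some $\eps>0$. For each $\nu$ there is then a counterexample $S_\nu,T_\nu\subset\F_{p_\nu}$ with $c=1/\nu$ and $N=N_\nu\geq\nu$. In particular \eqref{eq:char} holds. Let $S$ and $T$ be the corresponding internal sets, and include them in the language.

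The Pl\"unnecke--Ruzsa inequality \cite[Chapter 6]{TV} states that $|B+B|\leq\kappa|B|$ implies $|nB-nB|\leq\kappa^{2n}|B|$, for a finite subset $B$ of any abelian group. It gives
$$
\delta(nS-nS)\leq1,\qquad\delta(T^{(n)}/T^{(n)})\leq\tau:=\delta(T)
$$
for all $n$. By Lemma \ref{lem:hull}, the set $(S-S)\cup\{1,-1\}$ lies in a thin group $\widetilde S$. The failure of \eqref{eq:main} implies that
$$
\delta(\{(t,t')\in T^2:t'-t\in\widetilde S\})\geq\tau+\eps.
$$
Proposition \ref{prop:exist} gives thin groups $V,W$ such that $V$ and $\Lambda=T\cap M(V,W)$ have positive dimension. But $\delta(\Lambda^{(k)})\leq\delta(T^{(k)})\leq\tau$ for all $k$, contrary to Proposition \ref{prop:growth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BC}]
Suppose that the theorem fails for some $b$. Let $A_\nu\subset\F_{p_\nu}$ be a counterexample with $k=\nu$, and put $N_\nu=|A_\nu|$. Then $N_\nu\geq2$, $p_\nu\geq N_\nu^\nu$ and
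$$
N_\nu^b>|\nu(A_\nu\cdot A_\nu)|\geq\nu+1.
$$
So $N_\nu\to\infty$ and \eqref{eq:char} holds. Let $A$ be the ultraproduct of the sets $A_\nu$, and include it in the language. Then $\delta(A)=1$, while $\delta(n(A\cdot A))\leq b$ and $\delta(A^{(n)})\leq b$ for all $n$.

By Lemma \ref{lem:hull}, applied to $(A\cdot A)\cup(-A\cdot A)\cup\{0\}$, there is a thin group $W\supset A\cdot A$. The group
$$
V=\{v\in K:av\in W\text{ for all }a\in A\}
$$
is type-definable, contains $A$, and lies in a dilate of $W$. It is therefore thin and of positive dimension. Since $A\setminus\{0\}\subset M(V,W)$, Proposition \ref{prop:growth} shows that $\delta(A^{(n)})$ is unbounded. This is a contradiction.
\end{proof}

\end{document}
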